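\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\Hil}{\mathcal H}\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}\newcommand{\OO}{\mathcal O}\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}\newcommand{\K}{\mathcal K}\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}\newcommand{\V}{\mathcal V}\newcommand{\Cu}{\mathcal C}
\newcommand{\te}{\theta}\newcommand{\la}{\lambda}\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}\newcommand{\zd}{z^\dagger}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}\newcommand{\by}{\mathbf y}
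\newcommand{\rev}{\overleftarrow}
\DeclareMathOperator{\av}{av}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\title{On the Minimal Localization Length in Quantum Field Theories with Factorizing S-Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Local Observables in Models with Factorizing S-Matrices}

A factorizing S-matrix for one species of massive scalar particles in two dimensions is fixed by a single scattering function $S$. Following Schroer \cite{Sch97}, one can associate with every $S$ quantum fields localized in wedges. The algebra of a double cone is then an intersection of two wedge algebras, and the main problem is to decide whether it is non-trivial. Buchholz and Lechner \cite{BL04} observed that the modular nuclearity condition of \cite{BDL90} is sufficient for this. The condition holds for double cones of every size if $S=1$ \cite{BL04} or $S=-1$ \cite{Lec05}.

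Lechner \cite{Lec06,Lec08} went on to the regular scattering functions, those which are bounded and analytic on a strip wider than the physical one. In \cite{Lec06}, nuclearity is stated for all of them above a minimal size (Thm.~5.3.2), and for every size if $S(0)=-1$ (Thm.~5.3.4). The minimal size is conjectured there to be a mere effect of the estimates. However, both proofs rest on Prop.~5.2.7\,b) of that work, where the number of factors $S$ evaluated outside the physical strip is taken to be at most $n-1$, although it can be of order $n^2$. The later treatment by Alazzawi and Lechner \cite{AL17} gives, in the scalar case, nuclearity for regular $S$ with $S(0)=-1$ above a minimal size. To our knowledge, the existence of observables in arbitrarily small double cones has not been decided for any non-constant $S$. For the non-regular function $e^{ia\sinh\te}$ arising in \cite{GL07}, it has been open for double cones of any size.

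In this article both questions are answered for all scattering functions. Observables exist in \emph{every} double cone if and only if $S$ is one of the functions
\begin{equation}\label{Sb}
S_b(\te)=\frac{\sinh\te-ib}{\sinh\te+ib},\qquad 0\le b\le\infty .
\end{equation}
These belong to the free field ($S_0=1$), the Sinh-Gordon model ($0<b\le1$), the staircase model \cite{Zam06} ($1<b<\infty$) and the Ising model ($S_\infty=-1$). For any other $S$, the algebras of small double cones are trivial. So the conjecture just mentioned is false, and \cite[Thm.~5.3.4]{Lec06} fails, for instance, for $S=-S_1^{\,2}$. Observables exist in \emph{some} double cone if and only if the phase shift grows at most like $e^\te$, that is, at most linearly in the Mandelstam variable.

The first dichotomy has a counterpart in the physics literature. Studies of the thermodynamic Bethe ansatz, in part numerical, find a Hagedorn singularity for bosonic statistics or several CDD factors, but none for \eqref{Sb} \cite{MS00,CFLNZ21,CNS22}. For the Sinh-Gordon model, Kozlowski \cite{Koz23} proved that the form factor series of spacelike two-point functions converge, with $n$-th term at most $\exp(-cn^2/\log^3n)$. His proof uses the explicit form factors of point fields. The same exponent will appear below, uniformly on the unit ball of the wedge algebra.

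\subsection{Overview of this Article}

After recalling the models, we state the main result in Theorem \ref{main}. Section \ref{sec:wick} introduces wedge-local Wick polynomials, which are used in both directions of the proof. The nuclearity condition is verified in section \ref{sec:nuc}. In section \ref{sec:triv} we show that an exponentially large supply of tightly clustered many-particle states rules out local observables, and we construct such states. Section \ref{sec:end} contains the conclusions.

\subsection{Preliminaries on the Models}

The facts recalled here are taken from \cite[Ch.~3, 4]{Lec06} and need no regularity assumption. A \emph{scattering function} is a bounded continuous function on the strip $0\le\im\zeta\le\pi$, analytic in its interior, with
\[
\overline{S(\te)}=S(\te)^{-1}=S(-\te)=S(\te+i\pi),\qquad\te\in\R .
\]
It satisfies $|S|\le1$ and continues analytically across the boundary by reflection. Hence $S(\te)=S(0)e^{2i\delta(\te)}$ with an odd, real analytic, non-decreasing \emph{phase shift} $\delta$.

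The Hilbert space is $\Hil=\bigoplus_{n\ge0}\Hil_n$, where $\Hil_0=\C\Om$ and $\Hil_n\subset L^2(\R^n)$ is defined by
\begin{equation}\label{sym}
\Psi(\dots,\te_{k+1},\te_k,\dots)=S(\te_k-\te_{k+1})\,\Psi(\dots,\te_k,\te_{k+1},\dots).
\end{equation}
The projection $P_n$ onto $\Hil_n$ is the mean over the corresponding unitary representation of the symmetric group. The vectors of finite particle number form the subspace $\DD$. We use the associative product
\[
u\diamond v=\tbinom{p+q}{p}^{1/2}P_{p+q}(u\otimes v),\qquad u\in\Hil_p,\ v\in\Hil_q .
\]
On $\Psi\in\Hil_n$, the left and right Zamolodchikov operators act as
\[
\zd(u)\Psi=u\diamond\Psi,\quad z(\te)\Psi=\sqrt n\,\Psi(\te,\cdot),\quad
z'^\dagger(u)\Psi=\Psi\diamond u,\quad z'(\te)\Psi=\sqrt n\,\Psi(\cdot,\te),
\]
and all of them are smeared linearly. Let $T(\zeta)$ be multiplication by $\prod_jS(\zeta-\te_j)$. Then $[z',z]=[z'^\dagger,\zd]=0$ and
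\begin{equation}\label{comm}
[z'(u),\zd(\te)]=u(\te)T(\te),\qquad[z'^\dagger(u),z(\te)]=-u(\te)T(\te+i\pi).
\end{equation}
The algebra $\M$ of the right wedge is generated by the unitaries $e^{i\phi'(g)}$, where $\phi'(g)=z'^\dagger(g^+)+z'(g^-)$ and $g$ is a real test function supported in that wedge. Here $g^\pm\in L^2(\R)$, and $g^-$ has a bounded analytic extension to the strip with $g^-(\te+i\pi)=g^+(\te)$. The algebra $\M$ is a type III$_1$ factor with cyclic and separating vector $\Om$, and its modular data are
\[
(J\Psi)(\te_1,\dots,\te_n)=\overline{\Psi(\te_n,\dots,\te_1)},\qquad
(\Delta^{1/4}\Psi)(\te_1,\dots,\te_n)=\Psi(\te_1-\tfrac{i\pi}2,\dots,\te_n-\tfrac{i\pi}2).
\]
The spatial translation $U(s)$ multiplies by $\exp(-ims\sum_j\sinh\te_j)$, where $m>0$ is the mass. Put $\M(s)=U(s)\M U(-s)$ and $\E(\te)=\sum_j\cosh\te_j$. The objects to be studied are the algebra of the double cone of width $s>0$,
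\[
\A(\OO_s)=\M(-\tfrac s2)\cap\M(\tfrac s2)'=J\A(\OO_s)J,
\]
and the map
\[
\Xi(s):\M\to\Hil,\qquad\Xi(s)A=\Delta^{1/4}U(s)A\Om=e^{-ms\E}\Delta^{1/4}A\Om .
\]
Every double cone is a Poincar\'e transform of some $\OO_s$, and $\|\Delta^{1/4}A\Om\|\le\|A\|$.

\begin{theorem}\label{main}
Let $S$ be a scattering function.
\begin{itemize}
\item[A)] The following are equivalent: i) $\A(\OO_s)\ne\C1$ for all $s>0$; ii) $\Xi(s)$ is nuclear for all $s>0$; iii) $S=S_b$ for some $b\in[0,\infty]$.
\item[B)] The following are equivalent: i) $\A(\OO_s)\ne\C1$ for some $s>0$; ii) $\Xi(s)$ is nuclear for all sufficiently large $s$; iii) $\delta(\te)=O(e^\te)$ as $\te\to\infty$.
\end{itemize}
\end{theorem}

The implications ii)$\Rightarrow$i) are known \cite{BL04}. Indeed, nuclearity of $\Xi(s)$ yields a type I factor between the type III factors $\M(s)$ and $\M$ \cite{BDL90}, so the relative commutant is non-trivial. The implications iii)$\Rightarrow$ii) are Theorems \ref{thm:large} and \ref{thm:shg}, and i)$\Rightarrow$iii) are Theorems \ref{thm:small} and \ref{thm:none}.

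Condition B\,iii) is stable under products. It holds for $e^{ia\sinh\te}$, $a>0$, and for all regular $S$ with either sign of $S(0)$, since $\delta'$ is then bounded. It fails, for example, for the Blaschke product in the variable $\sinh\te$ with zeros $\pm\sqrt k+i/k$, $k\ge1$.

Below, $C,c>0$ denote constants which may change from line to line. Unless stated otherwise, they depend only on $S$. Bold letters denote blocks of real variables, $|\ba|$ is the length of a block, and $\rev\ba$ is the reversed block. Adding a number to a block means adding it to each entry, and $S(\bc-\bb)=\prod_{j,k}S(c_j-b_k)$.

\section{Wedge-Local Wick Polynomials}\label{sec:wick}

Normal ordered expressions in $z,\zd$ with analytic kernels were proposed in \cite{SW00}, and their localization was characterized by Bostelmann and Cadamuro \cite{BC15}. We prove the version needed here.

Let $\LL_n$ consist of the functions $f$ on the closed tube $0\le\im\zeta_1\le\dots\le\im\zeta_n\le\pi$ which are continuous, analytic in the interior, uniformly exponentially decreasing in $\re\zeta$, and satisfy \eqref{sym} on $\R^n$. By continuity, they are also analytic along complex lines in the faces of the tube. For $0\le k\le n$ put
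\[
f^k(\ba,\by)=f(\ba,\by+i\pi),\quad|\by|=k,\qquad
f^*(\zeta)=\overline{f(\bar\zeta_n+i\pi,\dots,\bar\zeta_1+i\pi)} .
\]
Then $f^k\in\Hil_{n-k}\otimes\Hil_k$, $f^*\in\LL_n$, $Jf^*=f^n$ and $\|(f^*)^k\|=\|f^{n-k}\|$.

For $f\in\LL_n$ and $\xi\in\LL_l$, the function $\binom{n+l}{l}^{1/2}f\diamond\xi$ is the sum of the terms
\[
f(\zeta_I)\,\xi(\zeta_{I^c})\prod_{i<j,\ i\notin I,\ j\in I}S(\zeta_j-\zeta_i),\qquad|I|=n .
\]
On the tube, each factor $S$ is evaluated in the physical strip. Hence
\begin{equation}\label{prod}
f\diamond\xi\in\LL_{n+l},\qquad\|(f\diamond\xi)^k\|\le\tbinom{n+l}{l}^{1/2}\max_j\|f^j\|\,\max_j\|\xi^j\| .
\end{equation}
In particular, $\LL_n$ contains the symmetrized products of Gaussians and is dense in $\Hil_n$.

For $f\in\LL_n$ we define on $\DD$ the operator $\Phi(f)=\sum_{k=0}^n\Phi_k(f)$, where
\[
\Phi_k(f)=\frac{\sqrt{n!}}{k!(n-k)!}\int f^k(\ba,\by)\,\zd(a_1)\cdots\zd(a_{n-k})\,z(y_1)\cdots z(y_k)\,d\ba\,d\by .
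\]
Equivalently,
\begin{equation}\label{act}
\Phi_k(f)\Psi=\tbinom nk^{1/2}\tbinom rk^{1/2}\int f^k(\cdot,\by)\diamond\Psi(\rev\by,\cdot)\,d\by,\qquad\Psi\in\Hil_r .
\end{equation}
Thus $\Phi(f)\Om=f$ and $\Phi_k(f)^*\supset\Phi_{n-k}(f^*)$.

\begin{lemma}\label{lem:wick}
For $f\in\LL_n$, $A\in\M$ and $\Psi,\Psi'\in\DD$,
\begin{equation}\label{local}
\langle\Phi(f)\Psi',A\Psi\rangle=\langle\Psi',A\,\Phi(f^*)\Psi\rangle .
\end{equation}
The same holds for $f\in U(-s)\LL_n\subset\LL_n$ and $A\in\M(-s)$, $s>0$.
\end{lemma}
\begin{proof}
We compute $[\phi'(g),\Phi(f)]$ from \eqref{comm}. The relations
\[
T(t)\zd(a)=S(t-a)\zd(a)T(t),\qquad z(y)T(t+i\pi)=S(y-t)T(t+i\pi)z(y)
\]
allow us to move each $T$ between the creators and the annihilators. The resulting factors $S$ are absorbed by the symmetry \eqref{sym} of $f^k$. With $c_k=\sqrt{n!}/(k!(n-k-1)!)$ and $|\by|=k<n$, this gives
\begin{align*}
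[z'(g^-),\Phi_k(f)]&=c_k\int f(\ba,t,\by+i\pi)\,g^-(t)\,\zd(\ba)T(t)z(\by),\\
[z'^\dagger(g^+),\Phi_{k+1}(f)]&=-c_k\int f(\ba,t+i\pi,\by+i\pi)\,g^+(t)\,\zd(\ba)T(t+i\pi)z(\by)
\end{align*}
as forms on $\DD$. Shifting $t$ by $i\pi$ shows that the two lines cancel. So $\Phi(f)$ commutes with $\phi'(g)$ on $\DD$, and \eqref{local} holds for polynomials in these fields.

Since $\phi'(g)$ has norm $O(\sqrt{r+1})$ on $\Hil_r$, the power series of a product of exponentials $e^{i\phi'(g)}$ converges absolutely on $\DD$. Such products span a weakly dense subalgebra of $\M$, and \eqref{local} is weakly continuous in $A$. The last statement follows from $U(-s)\Phi(f)U(s)=\Phi(U(-s)f)$ and $(U(-s)f)^*=U(-s)f^*$.
\end{proof}

We also record a formula for scalar products. Let $u,v,u',v'$ have particle numbers $p,q,p',q'$ with $p+q=p'+q'$. Splitting the symmetric group into double cosets yields
\begin{equation}\label{exch}
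\langle u\diamond v,u'\diamond v'\rangle=\sum\frac{\sqrt{p!\,q!\,p'!\,q'!}}{|\ba|!\,|\bb|!\,|\bc|!\,|\bd|!}
\int\overline{u(\ba,\bb)\,v(\bc,\bd)}\;S(\bc-\bb)\,u'(\ba,\bc)\,v'(\bb,\bd),
\end{equation}
where the sum runs over all block lengths compatible with $p,q,p',q'$.

\section{The Modular Nuclearity Condition}\label{sec:nuc}

Throughout this section $A\in\M$, $\|A\|\le1$, $n\ge1$, and
\[
\Psi=(A\Om)_n,\qquad\psi=\Delta^{1/4}\Psi .
\]
We write $\Pi_E$ for the projection onto $\{\E\le E\}$. It vanishes on $\Hil_n$ if $n>E$.

Nuclearity will be obtained by counting dimensions. Suppose that for each large integer $E$, the image of the unit ball under $\Xi(s)$ lies within $\eps_E$ of a subspace of dimension at most $d_E$, where $d_E\ge1$. Then
\begin{equation}\label{crit}
\textstyle\sum_Ed_{E+1}\,\eps_E<\infty\quad\Longrightarrow\quad\Xi(s)\text{ is nuclear}.
\end{equation}
Indeed, projecting onto the successive sums of these subspaces writes $\Xi(s)$ as a finite rank map plus a series of maps of rank at most $d_{E+1}$ and norm at most $\eps_E$.

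\subsection{Analytic Properties of the Wavefunctions}

The following lemma is a variant of \cite[Lemma 5.2.5, Cor.~5.2.6]{Lec06}, valid for all $S$.

\begin{lemma}\label{lem:ana}
\begin{itemize}
\item[a)] If $f\in\LL_p$, $v\in\Hil_q$ and $p+q\le n$, then $|\langle f\diamond v,A\Om\rangle|\le(2n)^p\|f^p\|\|v\|$.
\item[b)] For $u\in L^2(\R^p)$ and $v\in L^2(\R^{n-p})$, the function $t\mapsto\int\overline{u(\ba)v(\bd)}\,\psi(\ba+t,\bd)$ extends continuously to $-\frac\pi2\le\im t\le0$. The extension is analytic in the interior and bounded by $(2n)^n\|u\|\|v\|$. For $p=n$ this holds on $|\im t|\le\frac\pi2$.
\item[c)] $\psi$ is real analytic and continues to the tube $y_0:=-\frac\pi2<y_1<\dots<y_n<y_{n+1}:=\frac\pi2$, where
\[
|\psi(\te+iy)|\le(Cn)^n\prod_{k=0}^n(y_{k+1}-y_k)^{-1}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
a) The case $p=0$ is clear, and we use induction on $p$. Lemma \ref{lem:wick} gives $|\langle\Phi(f)v,A\Om\rangle|=|\langle v,Af^*\rangle|\le\|f^p\|\|v\|$. For $k\ge1$, apply the induction hypothesis to $f^k(\cdot,\by)\in\LL_{p-k}$ in \eqref{act}, and then the Cauchy-Schwarz inequality in $\by$. This yields
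\[
|\langle\Phi_k(f)v,A\Om\rangle|\le(n/2)^k(2n)^{p-k}\|f^p\|\|v\| .
\]
As $f\diamond v=\Phi_0(f)v$ and $1+(2n)^p\sum_{k\ge1}4^{-k}\le(2n)^p$, the claim follows.

b) By density, we may take $u,v$ to be linear combinations of products of Gaussians. Then $\int\overline{u(\ba-\bar t_1)v(\bd-\bar t_2)}\,\Psi(\ba,\bd)$ is entire in $(t_1,t_2)$ and bounded on tubes with bounded base. By a), it is bounded by $(2n)^n\|u\|\|v\|$ when $\im(t_1,t_2)$ is $(0,0)$, $(-\pi,0)$ or $(-\pi,-\pi)$. The three lines theorem extends this bound to the triangle spanned by these points. Now put $t_1=t-\frac{i\pi}2$ and $t_2=-\frac{i\pi}2$. For $p=n$ there is no variable $t_2$.

c) For $x\in\R^n$ let $F_x(\nu)=\int e^{-(\te-x)^2/2-i\nu\cdot\te}\,\Psi(\te)\,d\te$. Put $\sigma_0=0$ and $\sigma_p=\nu_1+\dots+\nu_p$. Taking for $f$ in a) the symmetrized product of the first $p$ Gaussians, we find
\[
|F_x(\nu)|\le(Cn)^ne^{-\pi\max_p\sigma_p}.
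\]
Let $\zeta_j=\te_j+iy_j-\frac{i\pi}2$ and $t_p=y_{p+1}-y_p$. Then $\sum_pt_p=\pi$ and $|e^{i\nu\cdot\zeta}|=\exp\sum_pt_p\sigma_p$. Splitting the integral according to which $\sigma_p$ is largest gives
\[
\int e^{\sum_pt_p\sigma_p-\pi\max_p\sigma_p}\,d\nu=\sum_{p=0}^n\prod_{r\ne p}t_r^{-1}=\pi\prod_{r=0}^nt_r^{-1}.
\]
Hence $(2\pi)^{-n}e^{(\zeta-x)^2/2}\int F_x(\nu)e^{i\nu\cdot\zeta}d\nu$ is analytic on the tube. The integrand is uniformly bounded, so boundary values exist as distributions. They equal $\Psi$ at $\im\zeta=0$ and $\psi$ at $y=0$. In particular the function does not depend on $x$, and the choice $x=\te$ gives the bound.

Finally, $\psi(\te)=\prod_{i<j}S(\te_j-\te_i)\,\psi(\rev\te)$ provides, locally near $\R^n$, a continuation into the opposite cone. By the edge of the wedge theorem, $\psi$ is real analytic.
\end{proof}

\subsection{Nuclearity above a Minimal Distance}

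In this subsection we assume $\delta(\te)=O(e^\te)$. The poles of $S$ may still come arbitrarily close to the real line. We therefore isolate them in finite Blaschke products, and seek estimates which depend only on the degrees of these products.

\begin{lemma}\label{lem:fact}
For each $a\in\R$ there are a finite Blaschke product $B_a$ on the unit disc and a function $\gamma_a$, analytic for $|x|<2$ and real for real $x$, such that
\[
S(a+x)=B_a(e^{ix})\,e^{2i\gamma_a(x)},\qquad\deg B_a+\sup_{|x|\le1}|\gamma_a(x)|\le Ce^{|a|}.
\]
Moreover, $B_{-a}(1/w)=1/B_a(w)$ and $\gamma_{-a}(-x)=-\gamma_a(x)$.
\end{lemma}
\begin{proof}
Let $\beta$ run through the zeros of $S(a+\cdot)$ in the strip, and put $u=-\log|S(a+\cdot)|\ge0$. The function $\omega(x)=(\log^+(4/|x+i|))^3$ is subharmonic in the upper half plane and vanishes for $\im x\ge3$. Green's formula gives
\[
\iint_{\im x>0}u\,\nabla^2\omega+2\pi\sum_\beta\omega(\beta)=\int_\R2\delta'(a+x)\,\omega(x)\,dx\le Ce^{|a|}.
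\]
Both $\omega$ and $\nabla^2\omega$ have a positive lower bound on the upper half of the disc $|x|<2$. So the number of zeros and the integral of $u$ there are at most $Ce^{|a|}$.

Let $B_a$ have the zeros $e^{i\beta}$ with $|\beta|<2$, and the value $B_a(1)=S(a)$. The quotient $S(a+x)/B_a(e^{ix})$ has neither zeros nor poles in the disc, so it equals $e^{2i\gamma_a}$ with $\gamma_a(0)=0$. The harmonic function $\im\gamma_a$ has $L^1$-norm at most $Ce^{|a|}$ on the disc, which bounds $\gamma_a$ for $|x|\le1$. The symmetries follow from $\overline{S(-\bar\zeta)}=S(\zeta)$.
\end{proof}

Next we study the resulting exchange structure on the torus $\T^n$, with variables $w_j=e^{ix_j}$. Let $B_{ij}$, $i\ne j$, be finite Blaschke products with $B_{ji}(1/w)=1/B_{ij}(w)$, and let $D=\sum_{i<j}\deg B_{ij}$. Put $Q_{ij}=\prod_\beta(w_i-\bar\beta w_j)$, the product running over the zeros of $B_{ij}$. Then $B_{ij}(w_j/w_i)$ equals $Q_{ji}/Q_{ij}$ up to a constant phase. For $\varphi\in L^2(\T^n)$ and a linear order $\prec$ of $[n]=\{1,\dots,n\}$, let
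\[
\varphi_\prec=\varphi\prod_{i<j,\ j\prec i}B_{ji}(w_i/w_j).
\]
Moving an index $j$ in front of its predecessor $i$ multiplies $\varphi_\prec$ by $B_{ji}(w_i/w_j)$. Hence the \emph{numerator} $\varphi_\prec\prod_{i\prec j}Q_{ij}$ is independent of $\prec$ up to a constant phase.

For $I\subset[n]$, choose an order in which $I$ is an initial segment. Let $N_I$ be the selfadjoint operator measuring the total degree of $\varphi_\prec$ in the variables $w_I=(w_i)_{i\in I}$. It does not depend on the chosen order, and the operators belonging to nested sets commute. Let $\K_K$, $K\ge0$, be the intersection of the spectral subspaces $\{N_I\le K\}$ over all $I$. The decomposition below is modelled on Harder-Narasimhan type filtrations, as they occur in \cite{SV21}.

\begin{lemma}\label{lem:torus}
\begin{itemize}
\item[a)] If $\varphi\in\K_K\cap\{N_{[n]}\ge-K\}$, its numerator contains only monomials $w^\alpha$ with $\sum_j|\alpha_j|\le3K+2D$.
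\item[b)] For each integer $K_0\ge0$ there is an orthogonal decomposition
\[
L^2(\T^n)=\K_{K_0}\oplus\bigoplus_{K>K_0}\ \bigoplus_{I\ne\emptyset}\G_{K,I}
\]
such that $N_I=K$ on $\G_{K,I}$. If $\varphi\in\G_{K,I}$ and $I$ is initial for $\prec$, then $\varphi_\prec$ has Schmidt rank at most $(n(K+D)+1)^n$ with respect to the splitting $(w_I,w_{I^c})$.
\end{itemize}
\end{lemma}
\begin{proof}
a) We have $\sum_{j\in I}\alpha_j\le K+D$ for every $I$, and $\sum_j\alpha_j\ge-K$. Take $I=\{j:\alpha_j>0\}$.

b) We start with the following observation. If $\varphi$ is a joint eigenvector of $N_{I\cap I'}$, $N_I$, $N_{I\cup I'}$ with eigenvalues $k_1,k,k_2$, then
\begin{equation}\label{super}
\varphi\in\{N_{I'}\le k_1+k_2-k\}.
\end{equation}
Indeed, in an order beginning with the blocks $I\cap I'$, $I\setminus I'$, $I'\setminus I$, the function $\varphi_\prec$ is homogeneous of degree $k_1+k_2-k$ in $w_{I'}$. Exchanging the second and third block multiplies it by power series in $w_i/w_j$ with $i\notin I'$ and $j\in I'$. This cannot raise the degree in $w_{I'}$.

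Let $K\ge1$, and let $p_I$ be the projection onto $\{N_I=K\}$. By \eqref{super}, $p_I\K_K\subset\K_K$. Define
\[
\G_{K,I}=\{\varphi\in\K_K:\ p_I\varphi=\varphi,\ p_{I'}\varphi=0\text{ for all }I'\subsetneq I\}.
\]
If $I\not\subset I'$, then \eqref{super} applies to $\G_{K,I}$ with $k_1\le K-1$ and gives $\G_{K,I}\subset\{N_{I'}\le K-1\}$. So these spaces are mutually orthogonal, and they are orthogonal to $\K_{K-1}$. If $\varphi\in\K_K\setminus\K_{K-1}$, choose a minimal $I$ with $p_I\varphi\ne0$. Then $p_I\varphi$ lies in $\G_{K,I}$ and is not orthogonal to $\varphi$. Therefore $\K_K=\K_{K-1}\oplus\bigoplus_I\G_{K,I}$.

The union of the $\K_K$ contains every $\varphi$ whose numerator is a Laurent polynomial, because $1/Q_{ij}$ is a monomial times a power series in $w_j/w_i$. It is therefore dense.

For the rank, let $\varphi\in\G_{K,I}$ and multiply $\varphi_\prec$ by the $Q_{ij}$ with $i\prec j$ and $i,j\in I$. The result is homogeneous of non-negative degree in $w_I$. Putting any $i\in I$ first shows that its degree in $w_i$ is at most $K+D$. So each exponent of $w_I$ takes at most $n(K+D)+1$ values.
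\end{proof}

\begin{proposition}\label{prop:approx}
Let $\la\ge1$, $E\ge2$ and $1\le n\le E$. There is a subspace $\V_n\subset\Hil_n$, independent of $A$, with
\[
\operatorname{dist}(\Pi_E\psi,\V_n)\le e^{-\la E},\qquad\dim\V_n\le\min\big\{e^{C\sqrt\la\,E},\,(\la E)^{Cn}\big\}.
\]
\end{proposition}
\begin{proof}
It suffices to reach the distance $C^ne^{-\la E}$, since $\la$ can then be increased by a constant. Put $R=\lceil\la E^2\rceil$, $h=\frac1{20}$ and $\Cu_r=[-rh,rh]^n$.

\emph{Step 1: Localization.} Cover $\{\E\le E\}$ by those cubes $a+\Cu_1$, $a\in(2h\Z)^n$, which meet it. Their centers satisfy $\sum_je^{|a_j|}\le3E$, and there are at most $(C\log E)^n$ of them. For a fixed center let
\[
B_{ij}=B_{a_j-a_i},\qquad\Gamma(x)=\sum_{i<j}\gamma_{a_j-a_i}(x_j-x_i),\qquad\psi_a(x)=e^{-i\Gamma(x)}\psi(a+x).
\]
By Lemma \ref{lem:fact}, $D\le CE^2$, and $|\Gamma|\le CE^2$ on the polydisc of radius $\frac12$. By \eqref{sym}, passing from $\psi_a$ to $(\psi_a)_\prec$ is the same as permuting the pairs $(a_j,x_j)$.

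Choose a trigonometric polynomial $0\le\chi_0\le1$ of degree at most $C\la E$, with $\chi_0\ge1-e^{-\la E}$ for $|x|\le h$ and $\chi_0\le e^{-\la E}$ for $2h\le|x|\le\pi$. It is obtained by convolving the indicator function of $[-\frac32h,\frac32h]$ with a normalized power of $1+\cos x$. Let $\chi(x)=\prod_j\chi_0(x_j)$. Let $\rho$ be the probability density proportional to $(h^2-t^2)^R$ on $[-h,h]$, and let $e_I$ be the indicator vector of $I$. On $\T^n$ we consider
\[
\varphi=\chi\,\psi_a\,1_{\Cu_2},\qquad\varphi^I=\chi\,\psi_a\int\rho(t)\,1_{\Cu_3+te_I}\,dt .
\]
The last integral equals $1$ on $\Cu_2$ and $0$ outside $\Cu_4$. Hence
\[
\|\varphi-\varphi^I\|\le\eps_a:=e^{-\la E}\|\psi\|_{L^2(a+\Cu_4)} .
\]

\emph{Step 2: High frequencies.} Let $\omega\in\G_{K,I}$ be a unit vector, with $K\ge\max(D,R)$. After a permutation we may assume that $I$ is initial. Then $\omega$ has Schmidt rank $r\le(3nK)^n$, and
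\[
\langle\omega,\varphi^I\rangle=\int\rho(t)e^{-iKt}G(t)\,dt,\qquad
G(t)=\int_{\Cu_3}\overline{\omega(x)}\,(\chi e^{-i\Gamma})(x+te_I)\,\psi(a+x+te_I)\,dx .
\]
For complex $|t|\le h$, the function $(\chi e^{-i\Gamma})(x+te_I)$ is bounded by $C^R$ on the polydisc $|x_j|\le6h$. So the suprema over $\Cu_3$ of the monomials in its Taylor series in $x$ have sum at most $2^nC^R$. Each monomial, as well as $1_{\Cu_3}$, is a product of functions of one variable. Lemma \ref{lem:ana}\,b) can thus be applied termwise to this series and to the Schmidt decomposition of $\omega$. It shows that $G$ continues analytically to the lower half of the disc $|t|\le h$, with $|G|\le C^R\sqrt r$.

We move the $t$-integral to the lower semicircle, where $|\rho(t)|\le(C|\im t|)^R$. Using $n\le R/2$ and $(3nR)^n\le C^R$, we obtain
\[
|\langle\omega,\varphi^I\rangle|\le(CR/K)^R\sqrt r\le(C'R/K)^{R/2}.
\]
For $I=[n]$ we may also use the upper half disc, with $r=1$. This gives the same bound for unit vectors with $N_{[n]}\omega=-K\omega$.

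Let $K_0=C_1R$ with an integer $C_1$, and let $\tilde\varphi$ be the orthogonal projection of $\varphi$ onto $\K_{K_0}\cap\{N_{[n]}\ge-K_0\}$. Recall that $N_{[n]}$ commutes with all $N_I$. Summing over $K>K_0$ for each $I$, Lemma \ref{lem:torus}\,b) yields
\[
\|\varphi-\tilde\varphi\|\le2^n(\eps_a+e^{-C_2R}),
\]
where $C_2$ is as large as we wish if $C_1$ is large.

Define $\tilde\psi(a+x)=e^{i\Gamma(x)}\tilde\varphi(x)$ for $x\in\Cu_1$. On $\Cu_1$ we have $1-\chi\le ne^{-\la E}$, and each point of $\R^n$ lies in at most $5^n$ cubes $a+\Cu_4$. Summing the squared errors over $a$ therefore gives $\|\Pi_E(\psi-\tilde\psi)\|\le C^ne^{-\la E}$.

\emph{Step 3: Counting.} The construction is covariant under permutations of the pairs $(a_j,x_j)$, so $\tilde\psi$ satisfies \eqref{sym}. It is linearly determined by the coefficients of the numerators of the functions $\tilde\varphi$. These coefficients are labelled by $n$ pairs $(a_j,\alpha_j)\in2h\Z\times\Z$, and a permutation of the pairs changes them only by a fixed phase. By Lemma \ref{lem:torus}\,a), the span $\V_n$ of all $\Pi_E\tilde\psi$ has dimension at most the number of $n$-element multisets of such pairs with
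\[
\textstyle\sum_je^{|a_j|}\le3E,\qquad\sum_j|\alpha_j|\le CR .
\]
This number is at most $(\la E)^{Cn}$. It is also at most
\[
e^{3E+C\sqrt R}\prod_{a\in2h\Z,\ \alpha\in\Z}\Big(1-\exp\big(-e^{|a|}-|\alpha|/\sqrt R\big)\Big)^{-1}\le e^{C'\sqrt R}.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:large}
If $\delta(\te)=O(e^\te)$, then $\Xi(s)$ is nuclear for all sufficiently large $s$.
\end{theorem}
\begin{proof}
Take $\la=ms\ge1$. The image of the unit ball lies within $\eps_E=(E+1)e^{-msE}$ of the space $e^{-ms\E}(\C\Om\oplus\bigoplus_{n\le E}\V_n)$. Its dimension is at most $d_E=e^{C\sqrt{ms}\,E}$. So \eqref{crit} applies once $\sqrt{ms}>C$.
\end{proof}

\subsection{The Sinh-Gordon and Staircase Models}

Let $S=S_b$ with $0<b<\infty$. Then $S(0)=-1$ and $\delta(\te)=\arctan(b^{-1}\sinh\te)$, so $\kappa=\delta'/\pi$ is a bounded, even \emph{probability} density. In Jensen's formula, the zeros of $\psi$ enforced by $S(0)=-1$ therefore balance the total phase of $S$ exactly. What remains is a positive definite pair interaction.

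\begin{proposition}\label{prop:shg}
For $n\ge4$, $L\ge1$ and $\te\in[-L,L]^n$,
\[
|\psi(\te)|\le\exp\big(Cn\log n-c\,n^2/L^3\big).
\]
\end{proposition}
\begin{proof}
We may assume $\psi(\te)\ne0$, so that the $\te_j$ are distinct. Let $a_1,\dots,a_n\in[0,1]$ be distinct. As $|\psi|$ is symmetric, we can relabel the pairs $(\te_j,a_j)$ such that $a_1<\dots<a_n$. On the closed unit disc define
\[
u(t)=\log|\psi(\te+ta)|\quad(\im t\ge0),\qquad u(t)=\log|\psi(\rev\te+t\rev a)|\quad(\im t\le0).
\]
This is possible by Lemma \ref{lem:ana}\,c). On the real axis the two analytic functions differ by the factor $\prod_{i<j}S(\te_{ji}+ta_{ji})$, where $\te_{ji}=\te_j-\te_i$ and $a_{ji}=a_j-a_i$. Hence $\frac1{2\pi}\nabla^2u$ is the counting measure of the zeros, minus the measure $\sum_{i<j}a_{ji}\,\kappa(\te_{ji}+ta_{ji})\,dt$ on the real axis.

The points $t=-\te_{ji}/a_{ji}$ are zeros, and they are distinct for almost all $a$. Dropping the other zeros from the Poisson-Jensen formula, we get
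\begin{equation}\label{jensen}
\log|\psi(\te)|\le\int_0^{2\pi}u(e^{i\vartheta})\frac{d\vartheta}{2\pi}-\sum_{i<j}(g_{ij}-\kappa*g_{ij})(\te_{ji}),\qquad g_{ij}(x)=\log^+\frac{|a_{ji}|}{|x|}.
\end{equation}
The sum is unchanged by relabelling. We now average over independent, uniformly distributed $a_j$. The smallest gap between the $a_j$ is less than $r$ with probability at most $n^2r$. So by Lemma \ref{lem:ana}\,c), the first term has mean at most $Cn\log n$. The mean of $g_{ij}(x)$ vanishes for $|x|\ge1$, and otherwise equals
\[
\int_{|x|}^1(1-r)^2\frac{dr}r=\int_0^1\tau_r(x)\,(r^{-2}-1)\,dr,\qquad\tau_r(x)=\max(r-|x|,0).
\]
Thus
\[
\log|\psi(\te)|\le Cn\log n-\frac12\int_0^1X_r\,(r^{-2}-1)\,dr,\qquad X_r=\sum_{i\ne j}(\tau_r-\kappa*\tau_r)(\te_{ji}).
\]
For $r\le1/n$ we use $X_r\ge-n^2r^2\|\kappa\|_\infty$. This range contributes at most $Cn$. For $r>1/n$ put $H_r=\sum_j1_{[\te_j,\te_j+r]}$. Restoring the terms $i=j$ and taking Fourier transforms gives
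\[
X_r\ge-nr+\frac1{2\pi}\int(1-\hat\kappa(k))\,|\hat H_r(k)|^2\,dk .
\]
The term $-nr$ contributes at most $n\log n$. The integrand is non-negative, and $1-\hat\kappa(k)\ge ck^2$ for $|k|\le1$. Since $H_r\ge0$ has integral $nr$ and support in $[-2L,2L]$, we have $|\hat H_r(k)|\ge nr/2$ for $|k|\le1/(2L)$. So the $k$-integral is at least $cn^2r^2/L^3$, and integration over $\frac14\le r\le\frac12$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:shg}
If $S=S_b$ with $0\le b\le\infty$, then $\Xi(s)$ is nuclear for every $s>0$.
\end{theorem}
\begin{proof}
For $b=0$ and $b=\infty$ this is the result of \cite{BL04} and \cite{Lec05}. Otherwise let $E$ be large. For $E^{2/3}<n\le E$, Proposition \ref{prop:shg} with $L=\log2E$ gives $\|\Pi_E\psi\|\le\exp(-E^{5/4})$. For $n\le E^{2/3}$ we use Proposition \ref{prop:approx} with $\la=\max(1,ms)$ and the second dimension bound. Then \eqref{crit} applies with $\eps_E=(E+1)e^{-msE}$ and $d_E=\exp(CE^{2/3}\log(\la E))$.
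\end{proof}

\section{Models without Observables in Small Regions}\label{sec:triv}

To prove that a relative commutant is trivial, one can try to approximate the vacuum projection by products of left and right localized operators. This idea was used for half-sided modular inclusions by Lechner and Scotford \cite{LS22}, and for twisted Araki-Woods algebras in \cite{CL23}. For double cones, the gap between the two wedges costs a factor $e^{-ms\E}$. We compensate for it by averaging over exponentially many Wick polynomials of high degree.

\subsection{A Criterion for Triviality}

\begin{lemma}\label{lem:mean}
Let $f_1,\dots,f_d\in\LL_n$ be pairwise orthogonal, let $g_1,\dots,g_d\in J\LL_{n+l}$, and let $d\ge\eta^{-2}$. Assume that $\|f_i^k\|\le B$ and $\|(Jg_i)^k\|\le B$ for all $k$, and that $\binom nk^4\|f_i^k\|\le B\eta^2$ for $0<k<n$. Then
\[
\Big\|\frac1d\sum_i\big(\Phi(f_i)-\Phi_n(f_i)\big)g_i\Big\|\le(n+1)(n+l)^{l/2}B^2\eta .
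\]
\end{lemma}
\begin{proof}
For $k<n$, a shift of $\by$ gives two expressions for the same function,
\[
X_k(\,\cdot\,;\,\cdot\,)=\frac1d\sum_i\int f_i(\cdot,\by+i\pi)\,g_i(\rev\by,\cdot)\,d\by
=\frac1d\sum_i\int f_i(\cdot,\by)\,g_i(\rev\by-i\pi,\cdot)\,d\by .
\]
Different $k$ lead to different particle numbers. By \eqref{act} and \eqref{exch}, the square of the norm in question is $\sum_{k<n}\sum_{j\le n-k}c_{kj}I_{kj}$, where
\begin{align*}
I_{kj}&=\int\overline{X_k(\ba,\bb;\bc,\bd)}\;S(\bc-\bb)\,X_k(\ba,\bc;\bb,\bd),\qquad|\bb|=|\bc|=j,\\
c_{kj}&=\tbinom nk\tbinom{n-k}j\tbinom{n+l}k\tbinom{n+l-k}j\le(n+l)^l\tbinom nk^2\tbinom n{k+j}^2 .
\end{align*}
Put $\eps_k=\max_i\|f_i^k\|$. The Cauchy-Schwarz inequality gives $|I_{kj}|\le\|X_k\|^2\le B^3\eps_k$.

For a second bound, insert the second expression for the conjugated $X_k$ and the first expression for the other one. Then $\bc$ can be shifted to $\bc+i\pi$, with $S(\bc-\bb)$ staying in the physical strip. After the shift, the integral involves the functions
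\[
f_i(\ba,\bb,\by)\,g_i(\rev\by-i\pi,\bc-i\pi,\bd)\qquad\text{and}\qquad
f_{i'}(\ba,\bc+i\pi,\by'+i\pi)\,g_{i'}(\rev{\by'},\bb,\bd).
\]
Hence $|I_{kj}|\le B^3\eps_{k+j}$.

Unless $(k,j)$ is $(0,0)$ or $(0,n)$, let $r\in\{k,k+j\}$ maximize $\binom nr$. Then $0<r<n$, and
\[
c_{kj}|I_{kj}|\le(n+l)^lB^3\tbinom nr^4\eps_r\le(n+l)^lB^4\eta^2 .
\]
In the two remaining cases the same bound holds, because the orthogonality of the $f_i$ gives $\|X_0\|^2\le B^4/d$. There are at most $(n+1)^2$ terms.
\end{proof}

Write $\av\zeta=\frac1n\sum_j\zeta_j$. A \emph{cluster function} is a function $v$ of the differences $\zeta_j-\zeta_i$ such that $v(\zeta)e^{-(\av\zeta)^2/2}$ lies in $\LL_n$. We define $v^k$ as before and put
\[
\|v\|_\circ^2=\int|v(\te)|^2e^{-(\av\te)^2}d\te .
\]
For $v\ne0$, let $\mathbb P_v$ be the probability measure proportional to this integrand. Under $\mathbb P_v$, the mean $\av\te$ is independent of the differences, and $|\av\te|\le1$ has probability greater than $\frac45$. Probabilities of events depending only on the differences can be computed from $|v|^2$ with any one variable held fixed.

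\begin{proposition}\label{prop:triv}
Let $S$ be non-constant and $\gamma,R>0$. Assume that for infinitely many $n$ there is a linear space of cluster functions, of dimension at least $e^{2\gamma n}$, whose non-zero elements satisfy
\begin{equation}\label{cluster}
\tbinom nk^4\|v^k\|_\circ\le e^{-2\gamma n}\|v\|_\circ\quad(0<k<n),\qquad\mathbb P_v(\E\le Rn)\ge\tfrac12 .
\end{equation}
Then $\A(\OO_s)=\C1$ whenever $msR<\gamma$.
\end{proposition}
\begin{proof}
Put $\eta=e^{-\gamma n}$. Choose orthonormal $v_1,\dots,v_d$ in the given space, with $d\ge\eta^{-2}$, and define
\[
f_i(\zeta)=v_i(\zeta)\exp\Big(-\tfrac12\big(\av\zeta-\tfrac{i\pi}2\big)^2+\tfrac{ims}2\sum_j\sinh\zeta_j\Big),\qquad g_i=Jf_i^*=f_i(\cdot+i\pi).
\]
Both $(f_i)$ and $(f_i^*)$ are orthogonal families in $U(-\frac s2)\LL_n$, and $\|f_i^k\|\le e^{\pi^2/8}\|v_i^k\|_\circ$. Consider the positive measure
\[
d\mu(\bb)=\frac1d\sum_i\big|f_i(\bb+\tfrac{i\pi}2)\big|^2d\bb=\frac1d\sum_i|v_i(\bb)|^2e^{-(\av\bb)^2-ms\E(\bb)}\,d\bb .
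\]
A contour shift shows that its total mass is $\Lambda=\frac1d\sum_i\langle f_i,g_i\rangle$. By \eqref{cluster}, $\Lambda\ge\frac12e^{-msRn}$.

Fix $A\in\A(\OO_s)$, $l\ge1$ and $\xi\in\LL_l$, and put $\Psi=(A\Om)_l$. We write $\approx$ for equality up to $O(n^C\eta)$, with constants depending on these data. For $n>l$, we evaluate
\[
Z=\frac1d\sum_i\langle f_i\diamond\xi,\,Ag_i\rangle
\]
in two ways. By \eqref{act} and \eqref{cluster}, $f_i\diamond\xi\approx\Phi(f_i)\xi$. So Lemmas \ref{lem:wick} and \ref{lem:mean} give
\begin{equation}\label{first}
Z\approx\frac1d\sum_i\langle\xi,A\,\Phi(f_i^*)g_i\rangle\approx\frac1d\sum_i\langle\xi,A\,\Phi_n(f_i^*)g_i\rangle=\Lambda\,\langle\xi,\Psi\rangle .
\end{equation}
Next let $G_i=J(f_i\diamond\xi)$, and recall that $JAJ\in\A(\OO_s)$. The same lemmas, together with \eqref{prod}, give
\[
\overline Z=\frac1d\sum_i\langle G_i,JAJ\,\Phi(f_i^*)\Om\rangle=\frac1d\sum_i\langle\Phi(f_i)G_i,JA\Om\rangle\approx\frac1d\sum_i\langle G_i,f_i^*\diamond J\Psi\rangle .
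\]
Since $J$ reverses the product $\diamond$, this means $Z\approx\frac1d\sum_i\langle f_i\diamond\xi,\Psi\diamond g_i\rangle$. By \eqref{exch},
\[
\langle f_i\diamond\xi,\Psi\diamond g_i\rangle=\sum_{j=0}^l\tbinom nj\tbinom lj\int\overline{f_i(\ba,\bb)\,\xi(\bc,\bd)}\;S(\bc-\bb)\,\Psi(\ba,\bc)\,g_i(\bb,\bd),\qquad|\ba|=|\bd|=j .
\]
For $j\ge1$ we shift $\bb$ to $\bb-i\pi$. The integral is then $O(\|f_i^{n-j}\|)$, so these terms are negligible. For $j=0$ we shift $\bb$ to $\bb-\frac{i\pi}2$. This yields
\begin{equation}\label{second}
Z\approx\Lambda\,\langle\xi,t_n\Psi\rangle,\qquad t_n(\bc)=\frac1\Lambda\int S\big(\bc-\bb+\tfrac{i\pi}2\big)\,d\mu(\bb).
\end{equation}

We have $|t_n|\le1$, and we claim that $t_n\to0$ pointwise. The set $\{\E>2Rn\}$ has measure at most $2e^{-msRn}$ with respect to $\mu/\Lambda$. On its complement, at least half of the $b_j$ lie in the compact set $\{\cosh b\le4R\}$. As $S$ is non-constant, $|S|<1$ on the line $\im\zeta=\frac\pi2$. So the integrand is bounded there by $q^{n/2}$ with $q=q(\bc)<1$, which proves the claim.

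If $msR<\gamma$, then $n^C\eta/\Lambda\to0$. Comparing \eqref{first} with \eqref{second} gives $\langle\xi,\Psi\rangle=0$. Since $\xi$ and $l\ge1$ were arbitrary, $A\Om\in\C\Om$. As $\Om$ is separating, $A\in\C1$.
\end{proof}

\subsection{Construction of Cluster Functions}

Our cluster functions have the shape familiar from form factors \cite{KW78}: a symmetric function times a product over pairs. Two elementary estimates will control them.

\begin{lemma}\label{lem:log}
\begin{itemize}
\item[a)] If $S\not\equiv-1$, then $\int_x^{x+1}\log|1+S(t)|\,dt\ge-C(1+|x|)$ for all $x\in\R$.
\item[b)] If $Y(t)=\sum_{k\in\Z,|k|\le D}y_ke^{2kt}$, then $\sum_k|y_k|e^{2kx}\le e^{CD}\exp\int_x^{x+1}\log|Y(t)|\,dt$.
\end{itemize}
\end{lemma}
\begin{proof}
a) The function $1+S$ has positive real part in the strip and is therefore outer \cite[Ch.~II]{Gar81}. So $\log|\frac12(1+S)|\le0$ is the Poisson integral of its boundary values. The harmonic measure of the point $x+\frac{i\pi}2$ has density at least $c$ on $[x,x+1]$. By Harnack's inequality, $\re(1+S(x+\frac{i\pi}2))\ge e^{-C(1+|x|)}$. Together these facts give the claim.

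b) Take $x=0$ and factorize $e^{2Dt}Y$ as a polynomial in $e^{2t}$. Then use $\int_0^1\log|e^{2t}-r|\,dt\ge\log(1+|r|)-C$, which holds uniformly in $r\in\C$.
\end{proof}

The next lemma singles out the family \eqref{Sb}.

\begin{lemma}\label{lem:F}
If $S$ is not of the form \eqref{Sb}, there is a function $F$, analytic on the closed strip, such that for real $\te$
\begin{gather*}
F(\te)=S(\te)F(-\te),\qquad|F(\te+i\pi)|=|\tanh\tfrac\te2|\,|F(\te)|,\\
|F(\zeta)|\le Ce^{-|\re\zeta|/2},\qquad\int_\te^{\te+1}\log|F|\ge-C(1+|\te|).
\end{gather*}
\end{lemma}
\begin{proof}
If $S(\te_0)=-1$ for some $\te_0>0$, put
\[
F(\zeta)=\frac{(1+S(\zeta))\cosh\frac\zeta2}{\sinh^2\zeta-\sinh^2\te_0}.
\]
The denominator has simple zeros at $\pm\te_0$ and $\pm\te_0+i\pi$, where $1+S$ vanishes too.

Otherwise write $S$ as a function of $x=\sinh\zeta$ in the upper half plane, which is possible because $S(i\pi-\zeta)=S(\zeta)$. Then $i(1-S)/(1+S)$ has non-negative imaginary part, and it is continuous, real and odd on $\R\setminus\{0\}$. By the Nevanlinna representation, it equals $\alpha x-b/x$ with $\alpha,b\ge0$. Thus
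\[
1+S=\frac{2i}{i+\alpha x-b/x}.
\]
The case $\alpha=0$ gives $S=S_b$ and is excluded. Hence $1+S(\zeta)=O(e^{-|\re\zeta|})$, and we put $F(\zeta)=(1+S(\zeta))\cosh\frac\zeta2$.

In both cases the claims follow from $S(\te+i\pi)=S(-\te)=\overline{S(\te)}$ and Lemma \ref{lem:log}\,a).
\end{proof}

\begin{theorem}\label{thm:small}
If $S$ is not of the form \eqref{Sb}, then $\A(\OO_s)=\C1$ for all sufficiently small $s>0$.
\end{theorem}
\begin{proof}
Let $n$ be large and $D=\lfloor n/20\rfloor$. We consider the functions
\[
v(\zeta)=Y(\zeta)\prod_{i<j}F(\zeta_j-\zeta_i),\qquad Y(\zeta)=\sum_\alpha y_\alpha e^{2\alpha\cdot\zeta},
\]
where $Y$ is symmetric and $\alpha\in\Z^n$ is restricted by $|\alpha_j|\le D$ and $\sum_j\alpha_j=0$. Each subset of $\{1,\dots,D\}$, together with its negative and filled up with zeros, gives an admissible multiset $\alpha$. So these functions form a space of dimension at least $2^D$.

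Normalize $\max|y_\alpha|=1$, and let $\Sigma(\te)=\sum_{i<j}|\te_i-\te_j|$. From
\[
2\alpha\cdot\te=\frac2n\sum_{i<j}(\alpha_i-\alpha_j)(\te_i-\te_j)\le\frac{\Sigma(\te)}5
\]
we get $|v(\zeta)|\le e^{Cn^2-\Sigma(\re\zeta)/4}$ on the tube. Hence $v$ is a cluster function. We claim that there is $L$, independent of $n$ and $v$, with
\begin{equation}\label{conc}
\mathbb P_v\big(\max_i|\te_i-\av\te|>L\big)\le e^{-8n}.
\end{equation}

Applying Lemma \ref{lem:log}\,b) to one variable after the other, and using Lemma \ref{lem:F}, we find $\int_{[0,1]^n}\log|v|\ge-Cn^2$. So $\|v\|_\circ\ge e^{-Cn^2}$ by Jensen's inequality. Since $\int e^{-\Sigma/4-(\av\te)^2}d\te\le C^n$, the upper bound on $|v|$ yields
\[
\mathbb P_v(\Sigma>C_1n^2)\le e^{-n^2}
\]
for a suitable constant $C_1$.

Now fix $i$ and the variables $\te_j$, $j\ne i$, and let $\tau$ be their mean. Assume $\sum_{j\ne i}|\te_j-\tau|\le4C_1n$, which holds whenever $\Sigma\le C_1n^2$. Lemmas \ref{lem:F} and \ref{lem:log}\,b) give
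\begin{gather*}
\prod_{j\ne i}|F(\te_i-\te_j)|\le e^{Cn-(n-1)|\te_i-\tau|/2},\qquad\sum_{j\ne i}\int_\tau^{\tau+1}\log|F(t-\te_j)|\,dt\ge-Cn,\\
|Y(\te)|\le e^{CD+2D|\te_i-\tau|}\exp\int_\tau^{\tau+1}\log|Y|\,d\te_i .
\end{gather*}
By Jensen's inequality, therefore,
\[
|v(\te)|^2\le e^{Cn-n|\te_i-\tau|/2}\int_\R|v|^2\,d\te_i .
\]
So the conditional probability of $|\te_i-\tau|>L$ is at most $e^{Cn-nL/2}$. As $|\te_i-\av\te|\le|\te_i-\tau|$, summation over $i$ proves \eqref{conc} for large $L$.

The second condition in \eqref{cluster} follows with $R=\cosh(L+1)$. Since $Y$ is $i\pi$-periodic in each variable,
\[
|v^k(\ba,\by)|=|v(\ba,\by)|\prod_{i,j}\big|\tanh\tfrac12(y_j-a_i)\big| .
\]
With $q=\tanh L<1$, \eqref{conc} implies $\|v^k\|_\circ\le(q^{k(n-k)}+e^{-4n})\|v\|_\circ$. Put $k'=\min(k,n-k)$. Then $\binom nk^4\le\min(n^{4k'},e^{3n})$ and $k(n-k)\ge nk'/2$, so
\[
\tbinom nk^4\|v^k\|_\circ\le\big((n^4q^{n/2})^{k'}+e^{-n}\big)\|v\|_\circ .
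\]
Thus Proposition \ref{prop:triv} applies with some $\gamma>0$.
\end{proof}

If the phase shift grows faster, one very fast particle can hold together a large number of slow ones. This makes $\gamma$ arbitrarily large while $R$ stays fixed.

\begin{theorem}\label{thm:none}
If $\limsup_{\te\to\infty}e^{-\te}\delta(\te)=\infty$, then $\A(\OO_s)=\C1$ for all $s>0$.
\end{theorem}
\begin{proof}
The increments $\delta(\Theta+1)-\delta(\Theta)$ are not $O(e^\Theta)$. So there is a sequence $\Theta\to\infty$ along which the equation $S(\Theta+t)=-1$ has $M$ distinct solutions $t_1,\dots,t_M\in[0,1]$, with $M/n\to\infty$ for $n=\lceil e^\Theta\rceil$. Given $\gamma>0$, put $D=\lceil e^{4\gamma}\rceil n$. Let $Y$ be a symmetric polynomial in $n-1$ variables $e^{2x_j}$, of degree at most $D$ in each. These polynomials form a space of dimension $\binom{D+n-1}{n-1}\ge e^{2\gamma n}$.

With $G(x)=\prod_{r=1}^M\big(\sinh\frac12(x-t_r)\big)^{-1}$, we define $v=\sum_{i=1}^nv_i$ by
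\[
v_i(\zeta)=\prod_{j<k}\big(1+S(\zeta_k-\zeta_j)\big)\cdot Y\big((x_j)_{j\ne i}\big)\prod_{j\ne i}G(x_j),\qquad x_j=\zeta_i-\zeta_j-\Theta .
\]
The only poles of $G$ with $|\im x|\le\pi$ are the simple poles $t_r$, and they are cancelled by zeros of $1+S$. Moreover, $G$ decays like $e^{-M|x|/2}$. So $v$ is a cluster function once $M>4D$.

Let $Y\ne0$, and let $Z_i\subset\R^n$ be the set where $|x_j|\le8$ for all $j\ne i$. At a point outside $Z_i$, choose $j$ with $|x_j|$ maximal. We have $|G(x_j)|\le e^{-M|x_j|/4}$, while $|G|\ge1$ on $[0,1]$. Apply Lemma \ref{lem:log} to $Y$ and to the $n-1$ factors $1+S$ which depend on $x_j$. For large $M/n$ this gives
\[
|v_i|^2\le e^{C(n+D+\Theta)|x_j|-M|x_j|/2}\exp\int_0^1\log|v_i|^2dx_j\le e^{-M|x_j|/4}\int_\R|v_i|^2dx_j .
\]
Integrating and summing over $j$, we find $\|v_i1_{Z_i^c}\|_\circ\le e^{-M}\|v_i\|_\circ$.

The sets $Z_i$ are disjoint for $\Theta>8$, and all $v_i$ have the same non-zero norm. Restricting $v$ to $Z_1$ gives $\|v\|_\circ\ge(1-ne^{-M})\|v_1\|_\circ\ge\frac12\|v_1\|_\circ$. In particular, $Y\mapsto v$ is injective, and $\bigcup_iZ_i$ has $\mathbb P_v$-probability at least $1-4n^2e^{-2M}$. On $Z_i\cap\{|\av\te|\le1\}$ we have $|\te_i-\Theta|\le10$ and $|\te_j|\le18$ for $j\ne i$. Since $e^\Theta\le n$, the second condition in \eqref{cluster} holds with $R=e^{19}$.

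In passing from $v_i$ to $v_i^k$, the factors $1+S$ and $Y$ keep their moduli. If $0<k<n$, at least one $x_j$ is shifted by $\pm i\pi$, and $|G(x\pm i\pi)|=|G(x)|\prod_r|\tanh\frac12(x-t_r)|$. Thus $|v_i^k|\le|v_i|$ everywhere, and $|v_i^k|\le(\tanh5)^M|v_i|$ on $Z_i$. It follows that
\[
\tbinom nk^4\|v^k\|_\circ\le16^n\cdot2n\big((\tanh5)^M+e^{-M}\big)\|v\|_\circ\le e^{-2\gamma n}\|v\|_\circ
\]
for large $M/n$. Since $\gamma$ was arbitrary, Proposition \ref{prop:triv} gives the claim.
\end{proof}

\section{Conclusion and Outlook}\label{sec:end}

The proof of Theorem \ref{main} is now complete. For the functions \eqref{Sb}, and in particular for the Sinh-Gordon model at every coupling, the hypothesis of \cite[Thm.~2.3.4]{Lec06} is satisfied. These models therefore have the split property for wedges. All their double cone algebras are hyperfinite type III$_1$ factors, satisfy Haag duality, and have the vacuum as a cyclic vector.

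For every other scattering function, the minimal localization length
\[
s_*=\inf\{s>0:\A(\OO_s)\ne\C1\}
\]
is strictly positive, and it is finite precisely when $\delta(\te)=O(e^\te)$.

We have not determined the value of $s_*$ when it is positive and finite, nor whether the split property sets in at the same distance. It would be interesting to compare $s_*$ with the critical radius of the thermodynamic Bethe ansatz found in \cite{CFLNZ21,CNS22}, and to extend the classification to matrix-valued scattering functions.

\end{document}
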